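\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
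\newcommand{\bn}{\mathbf{n}}
\newcommand{\Ghat}{\widehat{G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tw}{Tw}

\begin{document}

\title{Lie's classification problem for $p$-adic groups acting on $k[[t]]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. We classify, up to commensurability, the compact $p$-adic Lie subgroups of $\Aut(k[[t]])$ that are not arithmetically profinite. They correspond bijectively to pairs of Lie algebras $\bh\subset\bg$ in the category of isocrystals, with $\bg/\bh$ of degree $1$, where $\bh$ has an explicit form and a stability condition holds. We deduce that the dimension of such a group is at most $h(h+2)$, where the integer $h$ measures the growth of its ramification, and that this bound is sharp. We also show that an open subgroup of $\SL_{12}(\Z_p)$ occurs, while no open subgroup of $\SL_2(\Z_p)$ does.
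\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\Aut(k[[t]])$ be the group of $k$-algebra automorphisms of $k[[t]]$. A finite subgroup is the Galois group of $k((t))$ over a local subfield, and by theorems of Harbater \cite{Ha} and Katz--Gabber \cite{Ka} it comes from an action on a curve. Bleher, Chinburg, Poonen and Symonds \cite{BCPS} used these curves to look for explicit automorphisms. The ones they found have order $4$ and come from a supersingular elliptic curve in characteristic $2$. They therefore lie in the automorphism group of the formal group of that curve, a $2$-adic Lie group of dimension $4$.

This suggests asking for all the \defi{Lie subgroups} of $\Aut(k[[t]])$, by which we mean the compact subgroups that are $p$-adic Lie groups. The question is an analogue of Lie's problem of classifying the finite-dimensional transformation groups of the line. Galois theory still supplies examples: the group of a totally ramified $p$-adic Lie extension acts on its field of norms \cite{Wi83}. Wintenberger \cite{Wi80} proved that all abelian Lie subgroups arise in this way; see \cite{La}, \cite{Ke} and \cite[\S4]{Fe} for further work on the image of this construction. In this paper we classify the Lie subgroups whose ramification prevents them from being Galois groups.

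\subsection{Thick groups}

Let $v$ be the $t$-adic valuation. For $\sigma\in\Aut(k[[t]])$, put $j(\sigma)=v(\sigma t-t)$. For a Lie subgroup $G$, put $G[r]=\{\sigma\in G: j(\sigma)\ge r\}$.

\begin{definition}
Call a Lie subgroup $G$ \defi{thick} if $\sum_{r\ge1}1/(G:G[r])<\infty$.
\end{definition}

Equivalently, the Herbrand function of $G$ is bounded; that is, $G$ is not arithmetically profinite in the sense of \cite[\S2]{Fe}. Finite groups and groups coming from a field of norms are never thick \cite[\S3.3]{Wi83}. We prove nothing new here about groups that are not thick.

The ramification of a single automorphism can grow very irregularly. Inside a thick group it cannot. The following should be compared with Sen's theorem \cite{Se72} on Galois groups of $p$-adic fields.

\begin{theorem}\label{T:height}
If $G$ is thick, then there are an integer $h$ with $1\le h<\dim G$ and a number $b$ such that $j(\sigma^p)+b=p^h(j(\sigma)+b)$ for all $\sigma$ near $1$.
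\end{theorem}

We call $h$ the \defi{height} of $G$.

\subsection{Lie data}

An \defi{isocrystal} is a finite-dimensional vector space over $K_0=W(k)[1/p]$ with a bijective Frobenius-semilinear map $\varphi$. Its \defi{degree} is minus the $p$-adic valuation of $\det\varphi$, and its \defi{slope} is its degree divided by its dimension. For $n\ge1$, let $\bn_n$ be the simple isocrystal of dimension $n$ and degree $-1$. Then $\Delta_n=\End(\bn_n)$ is a central division algebra of dimension $n^2$ over $\Q_p$. For a Lie subalgebra $\fl\subseteq\Delta_n$, let
\[
 \bh(n,\fl)=(\fl\otimes K_0)\ltimes\bn_n,
\]
with $\bn_n$ abelian. This is a Lie algebra in the category of isocrystals, and its modules and their submodules are taken in that category. Call a module \defi{balanced} if it has degree $0$ and no submodule of positive degree.

\begin{definition}\label{D:datum}
A \defi{Lie datum} is a Lie algebra $\bg$ in isocrystals, of degree $0$, with a subalgebra $\bh$ isomorphic to some $\bh(n,\fl)$, such that
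\begin{enumerate}[\upshape (i)]
\item some faithful $\bg$-module is balanced as an $\bh$-module, and
\item no proper $\bh$-submodule of $\bg$ containing $\bh$ has degree $0$.
\end{enumerate}
\end{definition}

Call Lie subgroups $G$ and $G'$, acting on $k((t))$ and $k((t'))$, \defi{commensurable} if the two fields have a common finite extension on which some Lie subgroup acts, preserving both fields and inducing open subgroups of $G$ and $G'$. Our main theorem is the following.

\begin{theorem}\label{T:main}
There is a natural bijection between commensurability classes of thick groups and isomorphism classes of Lie data. If $G$ corresponds to $(\bg,\bh)$, then $\Lie G$ and $\bg$ become isomorphic over an extension field, and the height of $G$ is $\dim\bg-\dim\bh$.
\end{theorem}

In Lie's theory, a transitive action on the line is given by a subalgebra of codimension $1$. Here $\bg/\bh$ has \emph{degree} $1$ instead, and its dimension is arbitrary. Lie's bound of $3$ on the dimension of the group becomes part (a) of the next theorem.

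\begin{theorem}\label{T:which}\hfill
\begin{enumerate}[\upshape (a)]
\item A thick group of height $h$ has dimension at most $h(h+2)$. Equality occurs for every $h\ge1$.
\item No thick group is solvable or isomorphic to an open subgroup of $\SL_2(\Z_p)$.
\item For every $n\ge3$, some thick group is isomorphic to an open subgroup of $\SL_{4n}(\Z_p)$.
\end{enumerate}
\end{theorem}

\subsection{The group of lifts}

Let $F=k((t))$, let $C$ be its completed algebraic closure, and let $\Gal_F$ be its absolute Galois group. Let $\Ghat$ be the group of continuous automorphisms of $C$ that extend elements of $G$. It is a profinite group, an extension of $G$ by $\Gal_F$. If $G$ is finite or comes from a field of norms, then $\Ghat$ is the absolute Galois group of a local field.

Call $G$ and $G'$ \defi{isogenous} if, after some continuous $k$-isomorphism of the completed algebraic closures, $\Ghat\cap\Ghat'$ is open in both groups. We deduce Theorem~\ref{T:main} from the following description of $\Ghat$ and its representations.

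\begin{theorem}\label{T:lifts}\hfill
\begin{enumerate}[\upshape (a)]
\item Isogeny classes of thick groups correspond bijectively to pairs $(n,\fl)$, where $n\ge1$ and $\fl$ is a Lie subalgebra of $\Delta_n$ up to conjugacy. The class $(n,\fl)$ contains a group of automorphisms of a formal group of height $n(n+1)$.
\item Let $G$ be in the class $(n,\fl)$. Consider the continuous finite-dimensional $\Q_p$-representations of open subgroups of $\Ghat$, a morphism being a linear map that commutes with some open subgroup. This tensor category is equivalent to that of balanced $\bh(n,\fl)$-modules.
\end{enumerate}
\end{theorem}

\subsection{Methods and earlier work}

In Section~\ref{S:formal} we extract a formal group law from the multiplication of $G$, by interpolating between elements that nearly commute. It gives a bundle of Lie algebras $\cH$ of degree $-1$ on the Fargues--Fontaine curve. The rest of the argument rests on the fact that this degree is so small.

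The expectation that large groups of power series hide a formal group goes back to Lubin \cite{Lu}. The bundle $\cH$ plays the part of Sen's operator \cite{Se80}, and Proposition~\ref{P:kills} is the analogue of the fact that this operator kills locally analytic vectors \cite{BC}. Viewing bundles on the curve as tangent spaces is an idea from \cite{FS}. Theorem~\ref{T:lifts}(b) is modeled on the theorem of Colmez and Fontaine \cite{CF}.

The closest earlier description of a thick group that we know is due to Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou \cite{BMR}. They describe the action of the Morava stabilizer group on the last Lubin--Tate parameter by means of extensions of $\OO$ by $\OO(-1/n)$. Proposition~\ref{P:E} shows that every thick group carries such an extension.

\section{Ramification and formal groups}\label{S:formal}

\subsection{Notation}

Unless we say otherwise, $G$ is thick, $\fg=\Lie G$ and $d=\dim G$. Haar measures have mass $1$. We write $\fm$ for the maximal ideal of $\OO_C$, and $\widetilde F$ for the completed perfection of $F$.

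Put $c(\sigma)=\sigma t-t$, and let $\sigma\langle y\rangle$ be the series $\sigma t$ evaluated at $y$. Then $(\sigma\tau)t=\tau\langle\sigma t\rangle$ and $v(\sigma t-\tau t)=j(\tau^{-1}\sigma)$. Put $N(r)=(G:G[r])$. The sum defining thickness equals $\int_Gj$. There is a constant $A\ge1$ such that
\begin{equation}\label{E:growth}
 N(r)/r\longrightarrow\infty,\qquad N(2r)\le A\,N(r)\quad(r\ge2).
\end{equation}
The first assertion holds because $1/N(r)$ is nonincreasing and summable. The second holds because $G[r]/G[2r-1]$ is elementary abelian for integers $r\ge2$, and $G$ has finite rank.

\subsection{Expansions}

For a series $R=\sum R_aX^a$ in $e$ variables, let $R_{<L}$ be the sum of its terms of total degree $|a|<L$.

\begin{lemma}\label{L:interpolation}
Let $r$ be a positive integer, and let $R\in C[[X_1,\dots,X_e]]$ satisfy $v(R_a)\ge-|a|r/2$ for all $a$. Let $S$ be a set of $Q$ points of valuation at least $r$, with $v(s-s')\le\delta$ for $s\ne s'$. If $v(R)\ge P$ on $S^e$, then
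\[
 v(R_a)\ge\min(P-eQ\delta,\ Qr/2-|a|r).
\]
\end{lemma}

\begin{proof}
Choose $\pi$ of valuation $r/2$, and let $W(X)=\prod_{s\in S}((X-s)/\pi)$. Weierstrass division in the variables $X_l/\pi$ gives $R=R^{(0)}+\sum_lW(X_l)R^{(l)}$, where $R^{(0)}$ has degree less than $Q$ in each variable and each $R^{(l)}$ is integral in the $X_l/\pi$. By Lagrange's formula, the coefficients of $R^{(0)}$ have valuation at least $P-eQ\delta$. The other summands have valuation at least $Qr/2$ on the polydisc $v(X_l)\ge r$.
\end{proof}

Call $R$ an \defi{expansion} of a function $f\colon G^e\to C$ if for each $L$,
\[
 v\bigl(f(\sigma_1,\dots,\sigma_e)-R_{<L}(c(\sigma_1),\dots,c(\sigma_e))\bigr)\ge Lr-O(1)\quad\text{on } G[r]^e.
\]
Expansions are compatible with substitution. The next lemma shows that they are unique.

\begin{lemma}\label{L:unique}
Given $m$ and $e$, there is an $L$ such that any polynomial $R$ satisfying $v(R)\ge Lr-O(1)$ on $c(G[r])^e$ has no terms of degree at most $m$.
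\end{lemma}

\begin{proof}
Scale $R$ to be integral, and let $Q=2m+2$. By \eqref{E:growth}, $N(Q^2r)\ge QN(r)$ for infinitely many integers $r$. For these, apply Lemma~\ref{L:interpolation} with $\delta=Q^2r$. If $L>eQ^3$, we get $v(R_a)\ge r-O(1)$ for $|a|\le m$.
\end{proof}

\begin{proposition}\label{P:law}
The function $c(\sigma\tau)$ has an expansion $\Phi\in F[[X,Y]]$, and $\Phi$ is a commutative formal group law of finite height.
\end{proposition}

\begin{proof}
Fix $L$. Let $Q=6L$, choose $s$ with $2^s\ge4Q$, and let $B=QA^{s+2}$. For a large integer $r$, let $J=J(r)$ be the largest integer with $N(J)\le BN(r)$. Then $J\ge2^sr$ and $N(J)>BN(r)/A$, and $J(r)$ is nondecreasing.

The groups $G[r]/G[J]$ have bounded order, and $G$ is topologically finitely generated. Hence one open subgroup $U$ centralizes all of them. Let $\gamma_1=1,\gamma_2,\dots,\gamma_M$ represent $U/(U\cap G[r/2])$. By \eqref{E:growth},
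\[
 M\ge \frac{N(J)}{AB\,(G:U)}\ge J
\]
for large $r$. Let $\ell_1,\dots,\ell_M$ be the Lagrange polynomials for the nodes $\gamma_it$. The denominator of each $\ell_i$ has valuation $\sum_{l\ne1}j(\gamma_l)$. On the disc $v(y-t)\ge r/2$, the numerator has at least this valuation. Therefore the series
\[
 \Phi^r(X,Y)=\sum_i\ell_i(t+X)\,\gamma_i\langle t+Y\rangle-t
\]
satisfies $v(\Phi^r_a)\ge-|a|r/2$.

Let $\sigma,\tau\in G[r]$. Weierstrass division gives
\[
 \tau\langle y\rangle=\sum_i\ell_i(y)\,\tau\langle\gamma_it\rangle+u(y)\prod_i(y-\gamma_it)
\]
with $u$ integral. At $y=\sigma t$ the last term has valuation at least $M$. Also $\tau\langle\gamma_it\rangle\equiv\gamma_i\langle\tau t\rangle\pmod{t^J}$, by the choice of $U$. Thus
\begin{equation}\label{E:approx}
 v\bigl(c(\sigma\tau)-\Phi^r(c(\sigma),c(\tau))\bigr)\ge J.
\end{equation}

Let $\delta=J/2^s$. Then $N(\delta)/N(r+1)\ge B/A^{s+2}=Q$, so we may apply Lemma~\ref{L:interpolation} to $\Phi^{r+1}-\Phi^r$ and $Q$ points of $c(G[r+1])$. It gives
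\[
 v(\Phi_a^{r+1}-\Phi_a^r)\ge\min\bigl(J/2,\ (3L-|a|)(r+1)\bigr)\ge Lr\qquad(|a|<2L).
\]
So $\Phi^r_{<2L}$ converges as $r\to\infty$. The terms of $\Phi^r$ of degree at least $2L$ have valuation at least $Lr$ on $c(G[r])^2$. By \eqref{E:approx}, the limit polynomial therefore agrees with $c(\sigma\tau)$ on $G[r]^2$ modulo $t^{Lr}$ for all large $r$. By Lemma~\ref{L:unique}, the coefficients of these limit polynomials stabilize as $L\to\infty$. They define an expansion $\Phi$.

Uniqueness of expansions gives $\Phi(X,0)=\Phi(0,X)=X$ and associativity. A one-dimensional formal group law over a field is commutative \cite{Laz}.

The series $[p]_\Phi$ is an expansion of $c(\sigma^p)$. Suppose that it is zero. Then for each $L$, the $p$th power map sends $G[r]$ into $G[Lr]$ for large $r$. Near $1$ this map is injective and scales measure by $p^{-d}$, so $N(Lr)\le p^dN(r)$. For $L>p^d$ this contradicts \eqref{E:growth}.
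\end{proof}

\subsection{Linearization}

Let $h$ be the height of $\Phi$, and let $q=p^h$. Let $H_h$ be the Honda formal group law over $\F_p$, for which $[p](X)=X^q$. Its automorphisms have coefficients in $\F_q$, and $H_h(\fm)$ is a $\Q_p$-vector space. By \cite{Laz} there is an isomorphism $\theta\colon\Phi\to H_h$ over $C$. Put $b=v(\theta'(0))$. Choose a small $\Ad(G)$-stable lattice $\Lambda\subset\fg$, so that the $G(i)=\exp(p^i\Lambda)$ are uniform open normal subgroups.

\begin{proposition}\label{P:x}
If $\Lambda$ is small enough, there is an injective $\Q_p$-linear map $\xi\mapsto x_\xi$ from $\fg$ to $H_h(\fm)$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item We have $j(\exp\xi)+b=v(x_\xi)$ for $\xi\in\Lambda$.
\item For each $g\in\Ghat$ there is a $\chi\in\Aut(H_h)$ with $g(x_\xi)=\chi(x_{\Ad(g)\xi})$ for all $\xi$.
\item If $L_i\to\infty$ slowly enough, then uniformly for $\xi\in\Lambda$,
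\[
 \theta_{<L_i}\bigl(c(\exp p^i\xi)\bigr)^{1/q^i}\to x_\xi,\qquad
 q^{-i}\,v\Bigl(c(\exp p^i\xi)-(\theta^{-1})_{<L_i}\bigl(x_\xi^{q^i}\bigr)\Bigr)\to\infty .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For each $L$ we have
\[
 v\bigl(\theta_{<L}(c(\sigma^p))-\theta_{<L}(c(\sigma))^q\bigr)\ge Lj(\sigma)-O(1).
\]
Taking $L>q$ gives $j(\sigma^p)+b=q(j(\sigma)+b)$ near $1$.

Put $z_{L,i}(\xi)=\theta_{<L}(c(\exp p^i\xi))^{1/q^i}$. There is a $\kappa>0$ such that for fixed $L'\ge L$ and all large $i$, both $z_{L,i+1}-z_{L,i}$ and $z_{L',i}-z_{L,i}$ have valuation at least $\kappa L$ on $\Lambda$. Hence there are elements $x_\xi$ with $v(x_\xi-z_{L,i}(\xi))\ge\kappa L$ for all $\xi\in\Lambda$, once $i$ is large in terms of $L$. This gives (a) and (c).

We have $\exp(p^i\xi)\exp(p^i\eta)\equiv\exp(p^i(\xi+\eta))$ modulo $G(2i)$, and $j+b$ is at least a positive constant times $q^{2i}$ on $G(2i)$. Since $H_h$ is defined over $\F_p$, it follows that $x_{\xi+\eta}=H_h(x_\xi,x_\eta)$. By (a) the map is continuous and injective, so it extends linearly to $\fg$.

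For (b), let $P(X)=g\langle t+X\rangle-g\langle t\rangle$. Then $g(c(g^{-1}\sigma g))=P(c(\sigma))$. By uniqueness of expansions, $P$ is an isomorphism from $\Phi$ to the law ${}^g\Phi$ obtained by applying $g$ to the coefficients. Take $\chi={}^g\theta\circ P\circ\theta^{-1}$, which commutes with taking $q$th roots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:height}]
The formula was just proved. It shows that $\int_Gj$ is comparable to $\sum_ip^{(h-d)i}$, so $h<d$.
\end{proof}

The same sum shows that a closed subgroup of $G$ is thick if and only if its dimension exceeds $h$.

\section{The Sen algebra}\label{S:Sen}

\subsection{The Fargues--Fontaine curve}

Let $\cX$ be the Fargues--Fontaine curve of $C$ and $\Q_p$. We use the following facts from \cite{FF} and \cite[Chapter~II]{FS}.

Every vector bundle on $\cX$ is a direct sum of stable bundles $\OO(\lambda)$ with $\lambda\in\Q$. We have $H^0(\OO)=\Q_p$, and $H^0(\OO(\lambda))\ne0$ if and only if $\lambda\ge0$. So a subbundle of a trivial bundle $V\otimes\OO$ has degree at most $0$, with equality only if it is \defi{constant}, meaning of the form $W\otimes\OO$.

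There is a tensor functor from isocrystals to bundles that preserves degrees. For each $\lambda$, it is an equivalence between isoclinic isocrystals and semistable bundles of slope $\lambda$. The continuous $k$-automorphisms of $C$ act on $\cX$ and on the bundle of any isocrystal; we call this the \defi{standard action}.

The residue field $C^\sharp$ at a closed point of $\cX$ is an untilt of $C$. A coherent sheaf with nonnegative slopes has a sheaf of global sections on perfectoid spaces over $C^\sharp$, called its Banach--Colmez space. For $\OO(1/h)$ this is the perfectoid open unit disc with the group law $H_h$. In particular $H^0(\OO(1/h))=H_h(\fm)$, compatibly with the standard action and with $\End\OO(1/h)=\End(H_h)\otimes\Q$. For the skyscraper sheaf $C^\sharp$ it is the additive group over $C^\sharp$. By a theorem of Le Bras \cite{LB}, every homomorphism between such spaces comes from a unique map of coherent sheaves.

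\begin{lemma}\label{L:kernel}
Let $V\subset H^0(\OO(1/h))$ be a subspace of finite dimension $e$. If $e\le h$, then $V\otimes\OO\to\OO(1/h)$ is injective. If $e>h$, then it is surjective, and its kernel is isomorphic to $\OO(-1/(e-h))$ and lies in no proper constant subbundle.
\end{lemma}

\begin{proof}
The image has slopes in $[0,1/h]$, so it is either trivial or all of $\OO(1/h)$. In the first case the map is injective, because it is injective on sections. In the second case the kernel has degree $-1$ and no sections, so it is stable. Finally, $\OO(1/h)$ has no nonzero map to $\OO$.
\end{proof}

\begin{definition}
Let $\cG=\fg\otimes\OO$. The \defi{Sen algebra} $\cH$ of $G$ is the kernel of the map $\cG\to\OO(1/h)$ given by $\xi\mapsto x_\xi$.
\end{definition}

Thus $\cH\simeq\OO(-1/(d-h))$. Let $\Ghat$ act on $\cG$ through $\Ad$ and the standard action. By Proposition~\ref{P:x}(b), it preserves $\cH$.

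\subsection{Functions on discs}

A \defi{disc of depth $r$} is a perfectoid disc $v(y-y_0)\ge r$ over $C$. Its untilt over $C^\sharp$ has the same classical points. For a function $f$ on either, let $v_E(f)$ be the infimum of $v(f)$ on a set $E$ of classical points. The next lemma is a version of the two-constants theorem of potential theory.

\begin{lemma}\label{L:two}
Let $D\subset D'$ be discs of depths $r>r'$. Let $E\subset D$ be a compact set with a probability measure such that $\int_Ev(a-y)\,dy\le M<\infty$ for all $a\in E$. Let $f$ be an analytic function on $D'$ or on its untilt. Then
\[
 v_D(f)\ge\vartheta\,v_E(f)+(1-\vartheta)\,v_{D'}(f)\qquad\text{for } 0<\vartheta\le\frac{r-r'}{M-r'}.
\]
In particular, if $f$ vanishes on $E$, then $f=0$.
\end{lemma}

\begin{proof}
On the untilt, given $T$, Scholze's approximation lemma \cite[Corollary~6.7]{Sch} provides a function $f'$ on $D'$ with $\min(v(f),T)=\min(v(f'),T)$ everywhere. So we may work in characteristic $p$. After approximating and raising to a $p$-power, we may assume that $f$ is a polynomial, and then that $f=y-a$ with $a\in D'$.

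Normalize so that $r'=0$ and $0\in D$. Then $v_{D'}(f)=0$ and $v_D(f)=\min(v(a),r)$. It suffices to show that $\int_Ev(f)\le(M/r)v_D(f)$; this inequality is additive in the factors of $f$, which justifies the last reduction. If $a\notin D$, the integral equals $v(a)$. If $a\in D$, it is at most $M$, as we see on replacing $a$ by a nearest point of $E$.

For the last assertion, enlarge $D$ so that $r$ tends to $r'$.
\end{proof}

Let $a_0$ be the minimum of $v(x_\xi)$ on $\Lambda$, and let $r_i=a_0q^i-b$. We may assume that $r_0>1$. Let $D_i$ be the disc of depth $r_i$ about $t$. Since $\int_{G(i)}j=O(q^i)$, Lemma~\ref{L:two} applies to
\begin{equation}\label{E:discs}
 G(i)t\subset D_i\subset D_{i-1}
\end{equation}
and to the translates of these sets by $G$, with $\vartheta$ independent of $i$. It also applies to the set $\Omega=\{x_\xi:\xi\in\Lambda\}$.

\begin{lemma}\label{L:derivative}
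Fix a closed point of $\cX$, and let $\lambda\colon\fg\to C^\sharp$ be $\Q_p$-linear. Suppose that there are uniformly bounded analytic functions $f_i$ on the untilts of the $D_{i-1}$ such that $f_i(\exp(p^i\xi)t)\to\lambda(\xi)$ uniformly on $\Lambda$. Then the $C^\sharp$-linear extension of $\lambda$ kills the fiber of $\cH$.
\end{lemma}

\begin{proof}
Let $y_i(z)=t+(\theta^{-1})_{<L_i}(z^{q^i})$, with $L_i\to\infty$ slowly. For large $i$, this maps the disc $v(z)\ge a_0/q$ into $D_{i-1}$.

We claim that $f_i(y_i(x_\xi))\to\lambda(\xi)$ uniformly on $\Lambda$. Given $T$, we can fix $s\ge1$ so that $v(f_i-\lambda(\xi))\ge T$ on $\exp(p^i\xi)G(i+s)t$ for all large $i$. By Lemma~\ref{L:two}, $v(f_i-\lambda(\xi))\ge\vartheta T-O(1)$ on the disc of depth $r_{i+s}$ about $\exp(p^i\xi)t$, where the error is independent of $T$. By Proposition~\ref{P:x}(c), this disc contains $y_i(x_\xi)$ for large $i$. The claim follows.

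Choose $a'$ with $a_0/q<a'<a_0$. By Lemma~\ref{L:two} for $\Omega$, the functions $f_i\circ y_i$ converge uniformly on the untilt of the disc $v(z)\ge a'$. The limit $f$ satisfies $f(x_\xi)=\lambda(\xi)$. The function $f(H_h(z,z'))-f(z)-f(z')$ vanishes on $\Omega\times\Omega$, so it is zero, by Lemma~\ref{L:two} in each variable in turn.

The rule $f(z^q)=pf(z)$ now extends $f$ to a homomorphism on the whole open disc. By Le Bras's theorem, $f$ is induced by a map $\OO(1/h)\to C^\sharp$. So $\lambda$ factors through the fiber of $\cG/\cH$.
\end{proof}

\subsection{Two applications}

\begin{proposition}\label{P:kills}
Let $M$ be an isocrystal with bundle $\cV$, and let $\rho\colon G\to\Aut(M)$ be a continuous homomorphism. Suppose that $s\in H^0(\cV)$ satisfies $\rho(g)g(s)=s$ for all $g\in\Ghat$.
\begin{enumerate}[\upshape (a)]
\item We have $d\rho(\cH)s=0$.
\item If $\rho$ is trivial and $M$ is isoclinic of nonzero slope, then $s=0$.
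\end{enumerate}
\end{proposition}

\begin{proof}
The section $s$ is fixed by $\Gal_F$, so it descends to the curve of $\widetilde F$. Each coordinate $f$ of $s$ is therefore a convergent series $\sum f_a[t^a]$, with $a\in\Z[1/p]$ and $f_a\in K_0$. Given an untilt, $f\langle y\rangle=\sum f_a(y^a)^\sharp$ is analytic on the untilt of the circle $v(y)=1$, and $f\langle gt\rangle$ is the value of $gf$ in $C^\sharp$.

(a) Put $f_i=p^{-i}(f\langle y\rangle-f\langle t\rangle)$. Since $gs=\rho(g)^{-1}s$, the values $f_i(\exp(p^i\xi)t)$ converge uniformly to the corresponding coordinate of $-d\rho(\xi)s$. Let $m_i=v_{D_i}(f\langle y\rangle-f\langle t\rangle)$. Lemma~\ref{L:two} for \eqref{E:discs} gives
\[
 m_i\ge\vartheta\,(i\,v(p)-O(1))+(1-\vartheta)m_{i-1}.
\]
So $m_i\ge i\,v(p)-O(1)$, and the $f_i$ are uniformly bounded on the $D_{i-1}$. Apply Lemma~\ref{L:derivative} at every closed point.

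(b) The function $f\langle y\rangle-f\langle t\rangle$ vanishes on $Gt$, and hence on every disc of depth $r>1$ about $t$. Letting $r\to1$ shows that its Gauss norm on the circle is zero. So $f\in K_0$. Then $s$ is a $\varphi$-fixed vector of $M$, so $s=0$.
\end{proof}

\begin{proposition}\label{P:functorial}
Let $G'$ be a thick group acting on a subfield $F'=k((s))$ of $C$ whose completed algebraic closure is $C$. Suppose that $t\in\widetilde{F'}$ and $\Ghat'\subseteq\Ghat$. Then $\fg'\to\fg$ maps $\cH'$ into $\cH$.
\end{proposition}

\begin{proof}
Write $t=T(s)$, where $T$ is a series over $k$ with positive exponents in $\Z[1/p]$. We may assume that $\Lambda'$ maps into $\Lambda$. The function $T(y)-t$ is integral, and has valuation at least $r_i$ on $G'(i)s$. By Lemma~\ref{L:two}, it has valuation at least a positive constant times $q^i$ on $D'_{i-1}$.

So, if $L_i\to\infty$ slowly, the maps $\theta_{<L_i}(T(y)-t)^{1/q^i}$ send $D'_{i-1}$ into a fixed disc of positive depth about $0$. Their values at $\exp(p^i\xi')s$ tend uniformly to $x_\xi$, where $\xi$ is the image of $\xi'$. Compose them with the analytic function given by a linear form on a fiber of $\OO(1/h)$, and apply Lemma~\ref{L:derivative} to $G'$.
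\end{proof}

\section{Covers and quotients}\label{S:covers}

We use Ax's theorem \cite{Ax}, that the fixed field in $C$ of a closed subgroup of $\Gal_F$ is the completed perfection of the corresponding algebraic extension. We also use Kedlaya's theorem \cite{Ked}, that a continuous $k$-automorphism of $\widetilde F$ preserves $F$ up to a power of Frobenius. Together they show that $G$ and $G'$ are commensurable if and only if there is an isogeny under which $\Gal_F\cap\Gal_{F'}$ is open in both Galois groups.

\begin{proposition}\label{P:cover}
Let $G$ be any infinite Lie subgroup, and let $\Pi$ be open in $\Ghat$. Let $\Pi_0\subseteq\Gal_F$ be a closed normal subgroup of $\Pi$ such that $G'=\Pi/\Pi_0$ is a $p$-adic Lie group. Then $C^{\Pi_0}=\widetilde{F'}$ for a $\Pi$-stable field $F'=k((s))$, so that $\Ghat'=\Pi$. The group $G'$ is thick if and only if $G$ is, and in that case $\cH'\to\cH$ is an isomorphism.
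\end{proposition}

We call such a $G'$ a \defi{cover} of $G$.

\begin{proof}
Let $Z=\ker(G'\to G)$. The algebraic extension fixed by $\Pi_0$ is a totally ramified $Z$-extension of a finite extension of $F$. If it is finite, call it $F'$. Otherwise it is arithmetically profinite, and we let $F'$ be its field of norms, embedded in $C$ \cite[\S\S1.2, 4.2]{Wi83}. In both cases $s$ is a limit of $p$-powers of uniformizers $s_a$ of finite subextensions $F_a$.

Write $t$ as a power series in $s_a$. Weierstrass preparation gives
\[
 v(\sigma t-t)=[F_a:F]\int_{\Gal_F}v(\sigma s_a-\tau s_a)\,d\tau\qquad(\sigma\in\Pi).
\]
If $\sigma t\ne t$, we may pass to the limit. The $\Gal_F$-orbit of $s$ is the union of $Zs$ and a compact set disjoint from it. So there is a $\kappa>0$ such that for $g'\in G'$ whose image $g$ is close to but different from $1$,
\[
 j(g)=\kappa\int_Zj'(g'\tau)\,d\tau+O(1).
\]
Integrating over $g'$ proves the assertion about thickness.

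Now suppose that both groups are thick. Take $g'=\exp(p^i\xi)$ with $\xi\notin\Lie Z$. The maximum of $j'$ on $g'Z$ is comparable to $p^{h'i}$, so the formula shows that $p^{hi}$ is comparable to $\sum_{l\le i}p^{(h'-\dim Z)l}$. Hence $h'=h+\dim Z$. By Lemma~\ref{L:kernel}, $\cH'$ meets $\Lie Z\otimes\OO$ trivially. Thus the map $\cH'\to\cH$ of Proposition~\ref{P:functorial} is an injection between bundles of equal rank and degree.
\end{proof}

Two isogenous groups have a common cover up to Frobenius. By Propositions~\ref{P:functorial} and~\ref{P:cover}, an isogeny between thick groups therefore identifies their Sen algebras.

\begin{lemma}\label{L:descent}
Let $Z\le G$ be a closed subgroup of dimension $e<h$. Let $x\ne0$ be a $Z$-invariant element of $\widetilde F\cap\fm$. Suppose that for some $\kappa>0$ we have $v(gx-x)\ge\kappa p^{(h-e)i}$ for all $i$ and all $g\in G(i)$. Then $C$ is the completed algebraic closure of $K=k((x))$, and $\widehat Z$ is open in $\Gal_K$.
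\end{lemma}

\begin{proof}
Write $x=X(t)$ and $f(y)=X(y)-x$. Truncating $X$ gives polynomials $f_a$ in $y^{1/p^a}$, with coefficients in $K$, that converge to $f$. By Lemma~\ref{L:two}, the nonzero function $f$ does not vanish on any $D_i$.

Suppose that $t$ is not in the closure of $\overline K$. For $y$ close enough to $t$, we have $v(y-\alpha)=v(t-\alpha)$ for all $\alpha\in\overline K$, so $v(f_a(y))=v(f_a(t))\to\infty$. Thus $f$ vanishes near $t$, a contradiction. This proves the first assertion.

Let $w_i=v_{D_i}(f)$. By Lemma~\ref{L:two}, $w_i\ge\vartheta\kappa p^{(h-e)i}$. Let $\Pi_i\le\Gal_K$ be the stabilizer of $D_i$, and let $\beta_i$ be its index. Count the zeros of $f_a^{p^a}$ with weight $p^{-a}$. Their total weight in $\fm$ is $v(x)$, and $\Gal_K$ permutes them. So their weight in $D_i$ is at most $v(x)/\beta_i$. Letting $a\to\infty$ gives
\[
 w_{i+1}-w_i\le v(x)(r_{i+1}-r_i)/\beta_i .
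\]
The sets $\widehat Z\,\Pi_i$ decrease to $\widehat Z$, and their measures $(Z:Z[r_i])/\beta_i$ are comparable to $p^{ei}/\beta_i$. If $\widehat Z$ is not open, these measures tend to $0$. Then $w_i=o(p^{(h-e)i})$, a contradiction.
\end{proof}

\begin{proposition}\label{P:quotient}
Let $Z$ be a closed normal subgroup of $G$ of dimension $e<h$. Then $G$ is a cover of a thick group isomorphic to $G/Z$.
\end{proposition}

\begin{proof}
Shrink $\Lambda$ so that $Z(i)=Z\cap G(i)$ has index $p^{ei}$ in $Z(0)$. Put
\[
 u_i=\prod_{\tau\in Z(0)/Z(i)}(\tau t)^{1/p^{ei}}.
\]
The elements $u_{i+1}-u_i$, and $gu_i-u_i$ for $g\in Z(0)G(i)$, have valuation at least $(r_i-1)/p^{e(i+1)}$. So $x=\lim u_i$ exists, has valuation $1$, and satisfies the hypothesis of Lemma~\ref{L:descent} for $Z(0)$. Hence the fixed field of $\widehat{Z(0)}$ is the completed perfection of a finite extension of $k((x))$.

Since $G$ acts by isometries, it preserves this finite extension, by Kedlaya's theorem. Take the invariants of the finite group $Z/Z(0)$ in it. The action of $G/Z$ on the resulting local field is faithful, and is thick by Proposition~\ref{P:cover}.
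\end{proof}

\section{Equivariant vector bundles}\label{S:bundles}

An \defi{equivariant bundle} is a vector bundle on $\cX$ with a semilinear action of an open subgroup of $\Ghat$, continuous on sections over annuli. Maps, sections and subbundles are called equivariant if they are so for some open subgroup.

Call an equivariant bundle \defi{split} if it is a direct sum of semistable equivariant bundles. Such a bundle is the bundle of an isocrystal $M$, with the standard action twisted by a continuous homomorphism $\rho$ to $\Aut(M)$. We call $\rho$ its \defi{monodromy}, and the Lie algebra of the image its \defi{monodromy algebra}. In particular, semistable equivariant bundles of slope $0$ are the same as the representations in Theorem~\ref{T:lifts}(b).

The monodromy factors through a cover $G'$. So $\cH\simeq\cH'$ acts on the bundle through $d\rho$; this is the \defi{Sen action}. It is compatible with tensor products and duals, and on $\cG$ it is the adjoint action.

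\begin{proposition}\label{P:action}\hfill
\begin{enumerate}[\upshape (a)]
\item The Sen action preserves every equivariant subbundle of a split bundle. Every equivariant map between subquotients of split bundles commutes with it.
\item The monodromy algebra of a semistable $\cV$ is the smallest subspace $W\subseteq H^0(\End\cV)$ such that $W\otimes\OO$ contains the image of $\cH$.
\item If $\cV$ is semistable of nonzero slope and has a nonzero equivariant section, then $\cH$ acts faithfully on $\cV$.
\item The image of an equivariant map is a subbundle.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For maps between split bundles, apply Proposition~\ref{P:kills}(a) to a cover and the $\Hom$ bundle. For a subbundle $\cV_1\subset\cV$ of rank $e$, apply this to $\det\cV_1\to\bigwedge^e\cV$. For a map between subquotients, use the preimage of its graph.

(b) This follows from the last assertion of Lemma~\ref{L:kernel}, applied to a cover.

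(c) Pass to a cover through which $\rho$ factors and which fixes the section. If $\cH$ meets $\ker(d\rho)\otimes\OO$ nontrivially, then $\dim\ker\rho>h$ by Lemma~\ref{L:kernel}. So $\ker\rho$ is thick, which contradicts Proposition~\ref{P:kills}(b).

(d) Otherwise, comparing the determinants of the image and of its saturation gives a nonzero equivariant section of a line bundle of positive degree. By (a), $\cH$ acts trivially on this line bundle, which contradicts (c).
\end{proof}

In particular, $\cH$ is a Lie subalgebra of $\cG$, and its equivariant subbundles are ideals. From now on, all equivariant bundles are subquotients of split ones.

\section{The structure of the Sen algebra}\label{S:structure}

\subsection{The minimal ideal}

Let $\cN$ be a nonzero equivariant subbundle of $\cH$ of least rank $n$. Its Harder--Narasimhan filtration is equivariant, so it is semistable. Let $\fl$ be its monodromy algebra.

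\begin{proposition}\label{P:N}
The ideal $\cN$ is abelian, is its own centralizer in $\cH$, and lies in every nonzero equivariant subbundle of $\cH$. Moreover $\cN\simeq\OO(-1/n)$ and $\cH/\cN=\fl\otimes\OO$.
\end{proposition}

\begin{proof}
The degree of $\cN$ is negative, so by Proposition~\ref{P:action}(d) its Killing form is degenerate. By minimality the form is zero. Hence $\cN$ is solvable, and by minimality it is abelian.

Let $\cN'\supseteq\cN$ be its centralizer in $\cH$. Then $\deg\cN'\le-1$, while $\cH/\cN'$ embeds in the trivial bundle $\End\cN$. So $\deg\cN'=-1$, and $\cH/\cN'$ is constant. By Proposition~\ref{P:action}(b), it equals $\fl\otimes\OO$. Since $\cN'$ has no sections, it is stable. If $\cN\ne\cN'$, then the inclusion is an equivariant section of the semistable bundle $\Hom(\cN,\cN')$, which has positive slope and is killed by $\cN$. This contradicts Proposition~\ref{P:action}(c).

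An equivariant subbundle of $\cH$ that does not contain $\cN$ meets it trivially. It then centralizes $\cN$, so it is zero.
\end{proof}

Thus $\fl\subseteq\Delta_n$, and the pair $(n,\fl)$, up to conjugacy, is an isogeny invariant of $G$. Let $\fc\subseteq\fg$ be the smallest subspace with $\cN\subseteq\fc\otimes\OO$. It is a nonzero ideal.

Suppose that $\cN$ acts nontrivially, and hence faithfully, on a semistable bundle $\cV$. Let $\cA_\cV\subset\End\cV$ be the subbundle of those $\delta$ for which there is a scalar $\epsilon(\delta)$ with $[\delta,a]=\epsilon(\delta)a$ for all $a$ in $\cN$. It contains $\cN$, and $\cN$ acts trivially on $\cA_\cV/\cN$.

\begin{lemma}\label{L:tools}\hfill
\begin{enumerate}[\upshape (a)]
\item Among bundles killed by $\cN$, there is no nonzero equivariant map between semistable bundles of different slopes. On bundles killed by $\cN$, the functor $\gr$ given by the Harder--Narasimhan filtration is exact and faithful.
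\item We have $\fc=[\fc,\fc]$. If the monodromy of $\cN$ factors through $G$, then $\fc=\ker(\fg\to\fl)$.
\item If $\cN$ acts nontrivially on a representation of $\fg$, then it does not commute with $\fc$ there.
\item The bundle $\cA_\cV/\cN$ has no positive slopes.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first assertion follows from Proposition~\ref{P:action}(c). By induction on the rank, equivariant subbundles and quotients of such a semistable bundle are semistable of the same slope. Hence the Harder--Narasimhan filtration of a bundle killed by $\cN$ induces those of its equivariant subbundles and quotients. So $\gr$ is exact. It preserves ranks, so it is faithful.

(b) By (a), the map $\cN\to(\fc/[\fc,\fc])\otimes\OO$ is zero. For the second assertion, let $V=\ker(\fg\to\fl)$. Then $\cH\cap(V\otimes\OO)=\cN$, so $V=\fc$ by Lemma~\ref{L:kernel}.

(c) Otherwise the image of $\cN$ lies in the constant subbundle given by the center of the image of $\fc$. Then the image of $\fc$ is abelian, so it is zero by (b).

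(d) Pass to a cover through which the monodromy of $\cV$ factors. The preimage in $\cA_\cV$ of a subbundle of positive degree has degree at least $0$, so it is constant. The kernel of $\epsilon$ on it is also constant. This kernel contains $\cN$, so it contains the image of $\fc$. This contradicts (c).
\end{proof}

\subsection{The canonical extension}

\begin{proposition}\label{P:E}
There is an equivariant extension
\[
 0\longrightarrow\cN\longrightarrow\cE\stackrel{\epsilon}{\longrightarrow}\OO\longrightarrow0
\]
on which $\cN$ acts by $a\cdot\delta=\epsilon(\delta)a$. It is unique up to isomorphism, and $\cE\simeq\OO(-1/(n+1))$.
\end{proposition}

\begin{proof}
In both cases below, we embed $\cN$ by $a\mapsto-\ad a$.

\emph{Case 1: $\fl\ne0$.}
Let $\cE$ be the bundle of derivations of $\cH$ that act on $\cN$ by a scalar $\epsilon$ and on $\cH/\cN$ by zero. Since $\fl$ lies in a division algebra, the generic fiber of $\cN$ is a faithful semisimple $\fl$-module without invariants. So $\fl$ is reductive, and its cohomology with these coefficients vanishes in all degrees \cite[Theorem~10]{HS}. The vanishing of $H^2$ shows that $\cH$ is generically a semidirect product, so $\epsilon\ne0$. The vanishing of $H^1$ shows that $\ker\epsilon=\cN$ generically. Proposition~\ref{P:action}(d) gives exactness everywhere.

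\emph{Case 2: $\fl=0$.}
By Lemma~\ref{L:tools}(b), $\cN$ acts nontrivially on $\cG$. We first show that $\epsilon\ne0$ on $\cA_\cG$.

After passing to a finite cover, the monodromy of $\cN$ is trivial and the Zariski closure $\mathbf A$ of $\Ad(G)$ is connected. Let $B$ be the period ring defining $\cX$, which is a domain. The inclusion $\cN\subset\cG$ is given by a point $\iota$ of the affine space $\fg^n$ with coordinates in $B^{\varphi^n=p}$, and $g(\iota)=\Ad(g)^{-1}\iota$. The Zariski closure $Y$ of $\iota$ over $\Q_p$ is therefore an integral $\mathbf A$-stable cone.

Let $f\ne0$ be an $\mathbf A$-invariant rational function on $Y$, homogeneous of degree $e$. Then $\prod_{l=0}^{n-1}\varphi^l(f(\iota))$ is an invariant rational section of $\OO(e)$. By Proposition~\ref{P:action}(d), $\cX$ has no nonzero invariant effective divisor, so $e=0$. The field of $\mathbf A$-invariants is generated by its homogeneous elements, so all invariants have degree $0$. By Rosenlicht's theorem \cite{Ro}, rational invariants separate general orbits, so these orbits are stable under scalars. Hence there is a derivation $\nu\in\Lie\mathbf A\otimes\operatorname{Frac}B$ with $\nu\iota=\iota$. This shows that $\epsilon\ne0$.

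By Lemma~\ref{L:tools}(a) and (d), $\epsilon$ is nonzero on the first Harder--Narasimhan step of $\cA_\cG/\cN$, and this step has slope $0$. It is killed by $\cH=\cN$, so its monodromy is finite. It therefore has an equivariant section with $\epsilon=1$. Let $\cE$ be the preimage of the line spanned by that section.

In both cases the extension is not split as an extension of bundles. Indeed, a splitting would be the first Harder--Narasimhan step of $\cE$, so it would be stable under $\cN$. Thus $\cE$ has degree $-1$ and no sections, so it is stable. The Baer difference of two such extensions is killed by $\cN$, so it splits equivariantly by Lemma~\ref{L:tools}(a).
\end{proof}

\subsection{Isogeny classes}

Put $m=n(n+1)$. The bundle $\Hom(\OO(-1/n),\OO(-1/(n+1)))$ is isomorphic to $\OO(1/m)$. The Lie algebra
\[
 \fr=\{(l,\delta)\in\fl\times\Delta_{n+1}:\Trd l=\Trd\delta\}
\]
acts faithfully on it by $x\mapsto\delta x-xl$, and $\dim\fr=\dim\fl+n+m$. Let $R(n,\fl)$ be a small compact subgroup of $\Aut(H_m)$ with Lie algebra $\fr$, acting on the coordinate ring of $H_m$.

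\begin{proof}[Proof of Theorem~\ref{T:lifts}(a)]
For $R(n,\fl)$ and $\xi\ne0$, the number $j(\exp p^i\xi)$ is comparable to $p^{mi}$. So $R(n,\fl)$ is thick of height $m$. The coordinate $x$ of $H_m$ is a nonzero equivariant map $\cN_0\to\cE_0$, where $\cN_0=\OO(-1/n)$ and $\cE_0=\OO(-1/(n+1))$. Since proper quotients of $\cN_0$ have nonnegative degree, it is injective. Its cokernel is $\OO$, with finite monodromy by the condition on traces.

The annihilator of $x$ in $\fr\otimes\OO$ is an extension of $\fl\otimes\OO$ by $\Hom(\cE_0/\cN_0,\cN_0)\simeq\cN_0$. It contains the Sen algebra and has the same rank, so it is the Sen algebra. By Proposition~\ref{P:N}, its abelian equivariant subbundle $\cN_0$ is the minimal one. Thus $R(n,\fl)$ has invariants $(n,\fl)$.

Now let $G$ be any thick group with these invariants. Choose isomorphisms $\cN\simeq\OO(-1/n)$ and $\cE\simeq\OO(-1/(n+1))$. Pass to a cover through which the monodromy $\rho$ of $\cN\oplus\cE$ factors, and for which $\cN\to\cE$ is equivariant. This map is then a nonzero element $x\in H_m(\fm)\cap\widetilde F$ with
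\[
 gx=\rho(g)^{-1}(x)\qquad(g\in G).
\]
Since $\det\cN=\det\cE$, the monodromy algebra lies in $\fr$. The Sen algebra acts faithfully and kills $x$, so by comparing ranks it maps onto the annihilator of $x$ in $\fr\otimes\OO$. By Lemma~\ref{L:kernel} applied to $\fr x$, the monodromy algebra is all of $\fr$.

So $Z=\ker\rho$ has dimension $d-\dim\fr=h-m$. For $g\in G(i)$, the valuation $v(gx-x)$ is at least a positive constant times $p^{mi}$. By Lemma~\ref{L:descent}, $C$ is the completed algebraic closure of $k((x))$, and $\widehat Z$ is open in $\Gal_{k((x))}$. Hence $G$ is isogenous to $R(n,\fl)$ acting on $k((x))$.
\end{proof}

This isogeny carries $\cN\subset\cE$ to $\cN_0\subset\cE_0$, by any prescribed isomorphism $\cN\simeq\OO(-1/n)$ that identifies the monodromy algebra with $\fl$.

\section{The classification}\label{S:classification}

\subsection{Representations}

Identify $\cN$ with the bundle of $\bn_n$, and let $\bh=\bh(n,\fl)$. Let $M$ be an isocrystal with an action of $\fl$. Integrating the action and composing with the monodromy of $\cN$ gives a split bundle $[M]$ killed by $\cN$. By Lemma~\ref{L:tools}(b), every split bundle killed by $\cN$ arises in this way. By Lemma~\ref{L:tools}(a), the functor $M\mapsto[M]$ is fully faithful.

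Every equivariant subbundle $\cV\subset[M]$ comes from a subobject of $M$. Indeed, let $\nu$ be the endomorphism of $[M]$ that is multiplication by $\lambda$ in slope $\lambda$. The map $\cV\to[M]/\cV$ induced by $\nu$ vanishes after applying $\gr$, so it is zero. Hence $\cV$ is a sum of subbundles of the semistable summands, of the same slopes.

Let $\cT=\epsilon^{-1}(1)\subset\cE$, a torsor under $\cN$. If $M$ is an $\bh$-module, then $\bn_n$ lowers slopes, so it acts nilpotently. Let $\Tw(M)$ be the sheaf of polynomial maps $f\colon\cT\to[M]$ such that
\[
 f(\delta+a)=\exp(-a)f(\delta)\qquad(a\in\cN),
\]
where $a$ acts on $[M]$ through the module structure. This is an equivariant subbundle of $[M]\otimes\Sym^e\cE^\vee$ for large $e$. The functor $\Tw$ is an exact tensor functor that preserves ranks and degrees.

Both $\cH$ and $\Tw(\bh)$ are the bundle of affine vector fields on $\cT$ with linear part in $\fl\otimes\OO$. Under this identification, the Sen action on $\Tw(M)$ is the twist of the action of $\bh$ on $M$. Equivariant maps and subbundles respect the action of $\cN$, so they can be twisted back. Hence $\Tw$ is fully faithful, and the equivariant subbundles of $\Tw(M)$ are the twists of the submodules of $M$. In particular, $\Tw(M)$ is semistable of slope $0$ if and only if $M$ is balanced.

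\begin{proof}[Proof of Theorem~\ref{T:lifts}(b)]
It remains to show that every semistable $\cV$ of slope $0$ is a twist. We may assume that $\cN$ acts nontrivially on $\cV$. The maps $\Sym^e\cN\to\OO$ given by $\operatorname{tr}(a^e)$, for $e\ge1$, vanish by Lemma~\ref{L:tools}(a). So the action is nilpotent.

Let $\cV'$ be the sheaf of maps $f\colon\cT\to\cV$ with $f(\delta+a)=\exp(a)f(\delta)$. The Sen action of $\cN$ on $\cV'$ is trivial. The action on values gives a second action $\cN\otimes\cV'\to\cV'$, which is equivariant, and twisting by it recovers $\cV$. So it suffices to show that $\cV'$ is split.

Define $\cA'\subset\End\cV'$ in the same way as $\cA_\cV$, using the second action. Then $\cA'/\cN\simeq\cA_\cV/\cN$, so $\cA'$ has no positive slopes by Lemma~\ref{L:tools}(d). Thus $\gr_0\cA'$ is a subbundle of $\cA'$. Since $\gr$ is exact, $\gr\cA'$ consists of the endomorphisms $\delta$ of $\gr\cV'$ for which $[\delta,\cdot\,]$ acts on $\cN$ by a scalar. Multiplication by $\lambda$ on each $\gr_\lambda\cV'$ is such an endomorphism, and it is an equivariant section of $\gr_0\cA'$. It is therefore induced by an equivariant endomorphism of $\cV'$. The eigenbundles of that endomorphism split $\cV'$.
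\end{proof}

\subsection{Commensurability classes}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $G$ be thick. By Theorem~\ref{T:lifts}(b) and the full faithfulness of $\Tw$, the inclusion $\cH\subset\cG$ is the twist of an inclusion of Lie algebras $\bh\subset\bg$. Condition (i) of Definition~\ref{D:datum} follows by applying Theorem~\ref{T:lifts}(b) to a faithful representation of $\fg$. Condition (ii) follows from Lemma~\ref{L:kernel}. The pair $(\bg,\bh)$ depends only on the commensurability class, by Section~\ref{S:covers} and the uniqueness of $\cE$. Over the function field of $\cX$ the torsor $\cT$ is trivial, so $\fg$ and $\bg$ are isomorphic over an extension field. The height is $d-\operatorname{rank}\cH=\dim\bg-\dim\bh$.

Suppose that $G$ and $G'$ have isomorphic data. By the proof of Theorem~\ref{T:lifts}(a) and the remark after it, there is an isogeny between them that identifies the extensions $\cN\subset\cE$ compatibly with the given isomorphism. Twisting that isomorphism gives an isomorphism $\cG\to\cG'$ that is the identity on $\cH$. Its graph is a constant subbundle of $\cG\oplus\cG'$ containing $\cH$. By Lemma~\ref{L:kernel}, the graph contains the Lie algebra of the image of $\Ghat\cap\Ghat'$ in $G\times G'$. So both projections from this image have finite kernel, and $G$ and $G'$ are commensurable.

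Finally, let $(\bg,\bh)$ be a Lie datum with $\bh=\bh(n,\fl)$, and let $M$ be a module as in (i). Form $\Tw(M)$ for the group $R(n,\fl)$, and let $G'$ be a cover through which its monodromy $\rho$ factors. The subbundle $\Tw(\bg)\subseteq\End\Tw(M)$ has degree $0$, so it is constant. By (ii) and Proposition~\ref{P:action}(b), it is given by the monodromy algebra.

Let $Z=\ker\rho$. Since $\cH'$ acts faithfully on $\Tw(M)$, the map $\Lie Z\otimes\OO\to\cG'/\cH'$ is injective. Its image is a subbundle of degree $0$, by Proposition~\ref{P:action}(d), so $\dim Z<h'$. By Proposition~\ref{P:quotient}, $G'/Z$ is a thick group. Its datum is $(\bg,\bh)$.
\end{proof}

\section{Which groups can be thick}\label{S:which}

\begin{proof}[Proof of Theorem~\ref{T:which}]\hfill

(a) If $\cH$ acts faithfully on $\cG/\cH\simeq\OO(1/h)$, then $d-h\le h^2$. Otherwise $\cN$ kills $\cG/\cH$, and the bracket gives an equivariant map
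\[
 \cN\otimes(\cG/\cH)\longrightarrow\cH/\cN
\]
between semistable bundles killed by $\cN$. Suppose that this map is zero. Then $\cN$ is an ideal of $\cG$. The kernel of $\cG\to\End\cN$ is constant and contains $\cN$, so it contains $\fc$. Then $\cN$ is central in $\fc\otimes\OO$, so $\fc$ is abelian, contrary to Lemma~\ref{L:tools}(b). Hence the map is nonzero, and Lemma~\ref{L:tools}(a) gives $n=h$. Therefore $d=h+n+\dim\fl\le h(h+2)$.

For equality, let $\fl=\Delta_n$. Let $\mathbf e=\bn_n\oplus K_0$ be the $\bh$-module whose twist is $\cE$, and let $\bg=\mathfrak{pgl}(\mathbf e)$. Since $\cE$ is semistable, the adjoint module $\bg$ is balanced. The isocrystal $\bg/\bh\simeq\bn_n^\vee$ is simple. So $(\bg,\bh)$ is a Lie datum, of height $n$ and dimension $n(n+2)$.

(b) The Lie algebra $\fc$ is nonzero and perfect, so $G$ is not solvable. If $\fg=\mathfrak{sl}_2(\Q_p)$, then its standard representation corresponds to a $2$-dimensional balanced module on which $\bn_n$ acts nontrivially. This module has two slopes differing by $1/n$. But they are integers with sum $0$, which is impossible.

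(c) Take $\fl=0$. Let $M_+$ and $M_-$ be the simple isocrystals of slopes $1/(2n)$ and $-1/(2n)$. Any nonzero map of isocrystals $\mu\colon\bn_n\otimes M_+\to M_-$ makes $M=M_+\oplus M_-$ a faithful $\bh$-module. Its only nonzero proper submodule is $M_-$. So $M$ is balanced, and it corresponds to a $4n$-dimensional representation that is irreducible on every open subgroup. The monodromy algebra is therefore reductive. It is perfect by Lemma~\ref{L:tools}(b), so it is semisimple. Let $\bg\subseteq\End M$ be the corresponding Lie algebra. By the last part of the proof of Theorem~\ref{T:main}, it suffices to choose $\mu$ so that $\bg=\mathfrak{sl}(M)$.

Fix three independent vectors in $\bn_n$, and let $e,a,a'\colon M_+\to M_-$ be the maps by which they act. We require that $e$ be invertible, and that $1$, $e^{-1}a$ and $e^{-1}a'$ generate all linear endomorphisms of $M_+$ under the product $xy+yx$. This is a Zariski open condition on linear maps $\mu$. It is nonempty: a diagonal matrix with distinct entries generates the matrix units $E_{ii}$, a cyclic permutation matrix then gives the $E_{i,i+1}$ with indices modulo $2n$, and these give all the $E_{ij}$. The isocrystal of all linear maps $\bn_n\otimes M_+\to M_-$ is isoclinic of slope $0$, so its $\varphi$-fixed vectors are Zariski dense. Hence some map of isocrystals $\mu$ satisfies the condition.

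The slopes give a grading $\bg=\bg_-\oplus\bg_0\oplus\bg_+$, with $e,a,a'\in\bg_-$. By the graded Jacobson--Morozov theorem, $\bg_+$ contains the map $f=e^{-1}\colon M_-\to M_+$. So $\bg_-$ is closed under $(x,y)\mapsto[[x,f],y]=xfy+yfx$, and it therefore contains every linear map $M_+\to M_-$. The Killing form shows that $\dim\bg_+=\dim\bg_-$. Thus $\bg=\mathfrak{sl}(M)$.
\end{proof}

\end{document}
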